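\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Gen}{\operatorname{Gen}}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\dimP}{\dim_{\mathcal P}}

\title[Birkhoff averages along lines]{Multifractal Analysis for Birkhoff Averages along Lines, and Expansions in Several Bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the level sets of Birkhoff averages for a diagonal expanding map of the torus whose entries are pairwise multiplicatively independent. We prove that a level set of codimension less than one meets \emph{every} oblique line in a set of at least the expected dimension. For the generic points of an ergodic measure we find the dimension of the intersection exactly. In particular, if $\mu$ and $\nu$ are ergodic for $\times2$ and $\times3$ respectively, the numbers generic for both form a set of dimension $\max(0,\dim\mu+\dim\nu-1)$. We also obtain an approximate form of Graham's conjecture on $\binom{2n}{n}$ and the primes $3,5,7$, with the predicted counting exponent.
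\end{abstract}
\maketitle

\section{Introduction and statement of results}

Fix $d\geq1$ and pairwise multiplicatively independent integers $2\le p_0<p_1<\dots<p_d$. The map
\[
T(z_0,\dots,z_d)=(p_0z_0,\dots,p_dz_d)
\]
makes $\T^{d+1}=(\R/\Z)^{d+1}$ into the simplest kind of non-conformal repeller. For a continuous potential $\varphi:\T^{d+1}\to\R^m$ and $\alpha\in\R^m$, put
\[
\Lambda^\varphi_\alpha:=\Big\{z:\lim_{n\to\infty}\frac1n\sum_{k=0}^{n-1}\varphi(T^kz)=\alpha\Big\}.
\]
The size of this set is known. For a $T$-invariant probability measure $\mu$, let $h_i$ be the entropy of its projection to the coordinates $0,\dots,i$, let $h_{-1}=0$, and set
\[
D(\mu):=\sum_{i=0}^d\frac{h_i-h_{i-1}}{\log p_i}.
\]
Then
\begin{equation}\label{known}
\dimH\Lambda^\varphi_\alpha=\sup\Big\{D(\mu):\int\varphi\,d\mu=\alpha\Big\}.
\end{equation}
For $d=1$ this is due to Barral and Mensi \cite{BM}, and Reeve \cite{Reeve} extended it to Lalley--Gatzouras repellers. The general case is due to Barral and Feng \cite{BF}.

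We ask how large $\Lambda^\varphi_\alpha$ is on a \emph{given} line. The diagonal is the main example. There the averages are $\frac1n\sum_k\varphi(p_0^kx,\dots,p_d^kx)$, and the question is which statistics the expansions of a single number in several bases can have simultaneously.

Upper bounds for such slices are the subject of Furstenberg's intersection conjecture \cite{Fur}, proved by Shmerkin \cite{Shm} and Wu \cite{Wu}; see also \cite{AW,Austin}. Much less is known about lower bounds. If one prescribes the statistics in one base and asks for normality in the others, one can use the theorems of Host \cite{Host} and Hochman and Shmerkin \cite{HS}. If the averages are allowed to diverge, one can use large intersection properties, as in F\"arm \cite{Farm}. The stable intersections of Moreira and Yoccoz \cite{MY} require a perturbation of the system. For integers with mostly small digits in several bases there are results of Croot, Mousavi and Schmidt \cite{CMS} and Bloom and Croot \cite{BC}, valid when all the bases are large. We know of no earlier result showing, throughout the range predicted by counting dimensions, that the level sets meet the diagonal at all.

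An \emph{oblique segment} is the image in $\T^{d+1}$ of a non-degenerate segment of $\R^{d+1}$ whose direction has no zero coordinate. We write $\Gen(\mu)$ for the set of $z$ such that $\frac1n\sum_{k<n}\delta_{T^kz}\to\mu$ weakly, and $\dimP$ for packing dimension. The empty set has dimension zero.

\begin{theorem}\label{main}
Let $\mu$ be a $T$-invariant probability measure and $\ell$ any oblique segment.
\begin{enumerate}
\item[(i)] If $D(\mu)>d$, then $\dimH(\Gen(\mu)\cap\ell)\ge D(\mu)-d$.
\item[(ii)] If $\mu$ is ergodic, then
\[
\dimH(\Gen(\mu)\cap\ell)=\dimP(\Gen(\mu)\cap\ell)=\max(0,D(\mu)-d).
\]
\end{enumerate}
\end{theorem}

Combining (i) with \eqref{known} and Marstrand's slicing inequality \cite[Theorem 7.7]{Mat} gives the following.

\begin{corollary}\label{birk}
If $\dimH\Lambda^\varphi_\alpha>d$, then every oblique segment $\ell$ satisfies
\[
\dimH(\Lambda^\varphi_\alpha\cap\ell)\geq\dimH\Lambda^\varphi_\alpha-d.
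\]
Equality holds for almost every translate of $\ell$.
\end{corollary}

\begin{corollary}\label{bases}
For $0\le i\le d$ let $\mu_i$ be an ergodic measure for $x\mapsto p_ix$ on $\T$, of dimension $s_i=h(\mu_i)/\log p_i$. The set of $x$ which are generic for $\mu_i$ in base $p_i$ for every $i$ has Hausdorff and packing dimension
\[
\max\Big(0,\;1-\sum_{i=0}^d(1-s_i)\Big).
\]
\end{corollary}

For example, there is a set of dimension at least $0.44$ on which the binary digit $0$ has frequency $3/4$ while the ternary digit $1$ has frequency zero.

Our estimates are uniform in the line, so they also apply to integers.

\begin{theorem}\label{integers}
Let $A_i\subset\{0,\dots,p_i-1\}$ be non-empty sets with $\sigma:=\sum_i\log|A_i|/\log p_i>d$, and let $0<\epsilon<1/2$. Let $\mathcal N_\epsilon(N)$ be the number of positive integers $b\le N$ which, for every $i$, have at most $\epsilon\log N$ base-$p_i$ digits outside $A_i$. Then, as $N\to\infty$,
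\[
N^{\sigma-d-o(1)}\le\mathcal N_\epsilon(N)\le N^{\sigma-d+O(\epsilon\log(1/\epsilon))+o(1)}.
\]
If the $p_i$ are odd primes and $A_i=\{0,\dots,(p_i-1)/2\}$, the same bounds hold for the number of $b\le N$ such that each $p_i$ divides $\binom{2b}{b}$ at most $\epsilon\log N$ times.
\end{theorem}

Graham conjectured that $\binom{2b}{b}$ is coprime to $105$ for infinitely many $b$; the analogue for two odd primes is proved in \cite{EGRS}. For the primes $3,5,7$ we have $\sigma-d=0.02595\ldots$, the exponent predicted by the heuristic in \cite{Pom}. So for every $\epsilon>0$ there are infinitely many $b$ for which the part of $\binom{2b}{b}$ composed of $3$, $5$ and $7$ is at most $b^\epsilon$. Statements of this kind were obtained in \cite{CMS,BC} for sufficiently large primes. We do not prove Graham's conjecture itself.

The main contribution is the lower bound. Following Furstenberg \cite{Fur}, we repeatedly magnify the line. Its direction then moves by a rotation, and its position moves by an expanding map perturbed by the digits that we choose. From most positions, a long block of digits can be chosen with the desired statistics in all bases. The difficulty is that our choices determine the next position, which might be exceptional. Lemma \ref{equi} removes this difficulty. If the digits are chosen at random, by any rule which sees the position only to the precision of the current block, then the positions are almost uniformly distributed. The entropy deficit is at most $d\log 2$, however long the block is.

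We use the zero entropy of the rotation in the same spirit as Wu \cite{Wu} and Austin \cite{Austin}. For $d\ge2$ the rotation is not known to be minimal. As in \cite{CMS}, curvature compensates for this; here it enters through the restricted projection theorem of Gan, Guo and Wang \cite{GGW}. That theorem is not needed for two bases.

Section \ref{lemmas} contains the projection and entropy estimates. The lower and upper bounds are proved in Sections \ref{lower} and \ref{upper}, and Theorem \ref{integers} in Section \ref{int}. The last section contains remarks and a question.

\section{Dimension Lemmas}\label{lemmas}

We write $\|u\|$ for the distance from $u$ to $\Z$, and $\mathbf B(z,t)$ for a ball. Positive constants $c,C$ may change from line to line.

Let $V:=\prod_{i=1}^d[1,p_i)$. A \emph{standard segment} is one of the form
\[
z(x)=(x,\tau+xv),\qquad x\in[0,1],\qquad v\in V,\ \tau\in\T^d.
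\]
Put $a_0(n)=n$. For $i\geq1$ let $a_i(n)\ge0$ be the integer for which $v_ip_i^{a_i(n)}p_0^{-n}\in[1,p_i)$. Then $p_i^{a_i(n)}$ is comparable to $p_0^n$. The magnification $z\mapsto(p_i^{a_i(n)}z_i)_i$ sends the part of the segment above a $p_0$-adic interval of level $n$ onto another standard segment.

We shall magnify $L$ digits at a time. Put $B=p_0^L$ and
\[
Q(v):=\operatorname{diag}\big(p_1^{a_1(L)},\dots,p_d^{a_d(L)}\big),\qquad Rv:=B^{-1}Q(v)v.
\]
If $b\in\{0,\dots,B-1\}$ is the first base-$B$ digit of $x$, the magnified segment has parameters $Rv$ and $Q(v)\tau+bRv$. We identify $V$ with $\T^d$ through the coordinates $\log v_i/\log p_i$. Then $R$ is a rotation, and it is irrational in each coordinate.

Define $\pi_v:\R\times\R^d\to\R^d$ by $\pi_v(x,y)=y-xv$. Given a measure $\rho$ and parameters $\alpha,\eta,\delta$, call a pair $(z,v)$ \emph{heavy} if
\[
\rho\{z':|\pi_v(z'-z)|\le\delta\}\geq\delta^{\alpha-\eta}.
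\]

\begin{lemma}\label{proj}
Let $0<\alpha<d$ and $\eta>0$. There is $\gamma>0$ such that the following holds for all small $\delta$, uniformly in $L$. Let $\kappa$ be an $R$-invariant probability measure on $V$. Let $\rho$ be a measure on $[0,1]^{d+1}$ of mass at most one, with $\rho(\mathbf B(z,t))\le\delta^{-\gamma}t^\alpha$ for all $z$ and all $t\ge\delta$. Then the heavy pairs have $\rho\times\kappa$ measure at most $\delta^\gamma$.
\end{lemma}

\begin{proof}
Suppose first that $R$ is minimal, as it is when $d=1$. Then $\kappa$ is Haar measure, and $\kappa\{v:|\pi_vu|\le\delta\}\le C(\delta/|u|)^d$. Summing over dyadic values of $|z'-z|$ gives
\[
\iint\rho\{z':|\pi_v(z'-z)|\le\delta\}\,d\rho(z)\,d\kappa(v)\le C\delta^{\alpha-\gamma}.
\]
Markov's inequality proves the lemma for any $\gamma<\eta/2$.

In general we use the following weakened form of \cite[Theorem 2.1]{GGW}. Let $\Gamma:[0,1]\to\R^{d+1}$ be smooth, with $\Gamma',\dots,\Gamma^{(d+1)}$ everywhere linearly independent. A \emph{tube with parameter $s$} is the preimage of a $\delta$-mesh cube under
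\begin{equation}\label{ggwmap}
z\mapsto(\Gamma'(s)\cdot z,\dots,\Gamma^{(d)}(s)\cdot z).
\end{equation}
\begin{quote}
\emph{For $0<\alpha<d$ and $\eta>0$ there are $\gamma_0,c>0$ with the following property. Let $\rho'$ be a finite measure on the unit ball with $\rho'(\mathbf B(z,t))\le t^\alpha$ for all $z,t$. Let $\mathcal T$ be a family of tubes with parameters in $\delta\Z\cap[0,1]$, such that every point of the support of $\rho'$ lies in at least $\delta^{\gamma_0-1}$ of them. Then $|\mathcal T|\ge c\,\rho'(\R^{d+1})\,\delta^{-1-\alpha+\eta/2}$.}
\end{quote}

The measure $\kappa$ is invariant under the closed subgroup of $\T^d$ generated by the rotation. The identity component of this subgroup does not depend on $L$, and it projects onto each coordinate. Its Lie algebra is a rational subspace, and so contains an integer vector $w$ with no zero entry. Put $\theta_0=0$ and $\theta_i=w_i\log p_i$. By multiplicative independence, $\theta_0,\dots,\theta_d$ are distinct.

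Thus $\kappa$ is an average of the images of Lebesgue measure on $[0,1]$ under curves $s\mapsto(v_ie^{\theta_is})_i$, read modulo powers of $p_i$. Each curve consists of boundedly many arcs $s\mapsto(u_ie^{\theta_is})_i$, with the $u_i$ bounded above and below. After rescaling the coordinates by bounded factors, it therefore suffices to treat the curve $v(s)=(e^{\theta_is})_{i=1}^d$. We show that its heavy pairs $(z,s)$ have measure at most $\delta^{2\gamma}$.

Choose $\Gamma$ with $\Gamma'(s)=(g_ie^{-\theta_is})_{i=0}^d$, where $g_i=\prod_{j\ne i}(\theta_i-\theta_j)^{-1}$. The Vandermonde determinant shows that $\Gamma$ is admissible. Since $\sum_ig_i\theta_i^{\,l}=0$ for $0\le l<d$, the map \eqref{ggwmap} has the same kernel as $\pi_{v(s)}$.

Suppose that the heavy pairs have measure greater than $\delta^{2\gamma}$. Let $Y$ be the set of points which are heavy for a set of $s$ of measure at least $\delta^{2\gamma}/2$. Then $\rho(Y)\geq\delta^{2\gamma}/2$. Let $\mathcal T$ consist of the tubes whose $C\delta$-neighbourhood has $\rho$-mass at least $\delta^{\alpha-\eta}$. Then $|\mathcal T|\le C\delta^{-1-\alpha+\eta}$, and each point within $2\delta$ of $Y$ lies in at least $c\delta^{2\gamma-1}$ tubes of $\mathcal T$. Let $\rho'$ be $c\delta^\gamma\rho|_Y$ convolved with the uniform probability measure on $\mathbf B(0,\delta)$. If $2\gamma<\gamma_0$, the quoted theorem gives $|\mathcal T|\geq c\delta^{3\gamma-1-\alpha+\eta/2}$. For $\gamma<\eta/6$ and small $\delta$ this is a contradiction.
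\end{proof}

For a discrete random variable $X$, we write $\Prob(X\mid\mathcal A)$ for the conditional probability of the value which $X$ takes. We use $H$ for entropy and $I$ for mutual information, and we need three standard facts.
\begin{enumerate}
\item[(I1)] If $\mathcal A\subset\mathcal B$, the ratio $\Prob(X\mid\mathcal A)/\Prob(X\mid\mathcal B)$ has expectation at most one. Consequently, if $I(X_k;\mathcal B_k\mid\mathcal A_k)=o(k)$, the logarithm of the corresponding ratio is $o(k)$ in probability.
\item[(I2)] If $P$ has relative entropy $J$ with respect to $P'$, then every event $S$ satisfies $P(S)\le(J+\log2)/\log(1/P'(S))$.
\item[(I3)] If $(\xi_n,v(n))$ is stationary, $\xi_n$ takes finitely many values and $v(n+1)=Rv(n)$, then $I(\xi_0,\dots,\xi_{k-1};v(0))=o(k)$. This is the Abramov--Rokhlin formula together with the zero entropy of a rotation.
\end{enumerate}

\begin{defn}
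A \emph{line process} is a stationary sequence $(e_n,v(n),\tau(n),b_n)_{n\in\Z}$, where $v(n)\in V$, $\tau(n)\in\T^d$ and $b_n\in\{0,\dots,B-1\}$, such that
\begin{equation}\label{rec}
v(n+1)=Rv(n),\qquad \tau(n+1)=Q(n)\tau(n)+b_nv(n+1)\pmod 1.
\end{equation}
Here $Q(n):=Q(v(n))$. The \emph{label} $e_n$ takes finitely many values and determines $Q(n)$.
\end{defn}

Line processes arise as follows. Take random finite sequences which satisfy \eqref{rec} and whose lengths tend to infinity. Move the origin to an independent, uniformly distributed time, and pass to a weak limit along a subsequence. In the limit each coordinate of $v(0)$ is Haar distributed. The discontinuities in \eqref{rec} therefore have probability zero, and the limit is a line process. We call it a \emph{limit process}.

For a line process, let $\G$ be generated by all the $e_n$ and $v(n)$. Let $\F_0$ be generated by $\G$, the $\tau(n)$ with $n\le0$, and the $b_n$ with $n<0$. Put
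\[
h:=H(b_0\mid\F_0).
\]
The shifts of $\F_0$ increase to the full $\sigma$-algebra, so $\F_0$ contains the invariant sets modulo null sets. Hence the conditional law of $b_0$ given $\F_0$ is unchanged on passing to almost every ergodic component. Also $H(b_0,\dots,b_{k-1}\mid\F_0)=kh$.

We represent points of $\T^d$ in $[0,1)^d$, take integer parts coordinatewise, and put
\[
[\tau(n)]_k:=\lfloor Q(n)\cdots Q(n+k-1)\tau(n)\rfloor.
\]
This specifies $\tau(n)$ to a precision comparable to $B^{-k}$. Next put
\[
x_n:=\sum_{j\ge0}b_{n+j}B^{-j-1},\qquad y(n):=\tau(n)+x_nv(n)\pmod 1.
\]
By \eqref{rec}, $y(n+1)=Q(n)y(n)$ modulo one. Finally let
\[
w_n:=(b_n,\lfloor Q(n)y(n)\rfloor),\quad Z_k:=(w_0,\dots,w_{k-1}),\quad E_k:=(e_0,\dots,e_{k-1}).
\]
The pair $(E_k,Z_k)$ specifies a box which contains $(x_0,y(0))$ and has sides comparable to $B^{-k}$. Put $s:=\lim_kH(Z_k\mid\G)/k$.

\begin{lemma}\label{key}
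If a line process is ergodic and $h>0$, then
\[
g:=\liminf_{k\to\infty}\frac1kH([\tau(0)]_k\mid\G)\geq d\log B
\qquad\text{and}\qquad s\ge h+d\log B.
\]
\end{lemma}

\begin{proof}
Given $\G$, the word $Z_k$ determines $b_0,\dots,b_{k-1}$ and leaves boundedly many possibilities for $[\tau(0)]_k$. So
\[
H(Z_k\mid\G)\geq H([\tau(0)]_k\mid\G)+H(b_0,\dots,b_{k-1}\mid\F_0)-O(1),
\]
and hence $s\ge g+h$. It now suffices to prove that
\begin{equation}\label{gmin}
g\ge\min(s,d\log B),
\end{equation}
because $h>0$ excludes the alternative $g\geq s$.

Fix $0<\alpha<\min(s/\log B,d)$ and $\eta>0$. Take $\gamma$ from Lemma \ref{proj} and put $\delta=B^{-k}$. Let $\Omega_k$ be the event that
\begin{align}
\Prob(Z_j\mid E_k)&\le\delta^{-\gamma/2}B^{-\alpha j}\quad\text{for all }0\le j\le k,\label{c1}\\
\Prob(Z_k\mid\G)&\le\delta^{-\eta}\,\Prob(Z_k\mid E_k),\label{c2}\\
\Prob(E_k,Z_k\mid v(0))&\le\delta^{-\gamma/2}\,\Prob(E_k,Z_k).\label{c3}
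\end{align}
We claim that $\Prob(\Omega_k)\to1$. The conditional Shannon--McMillan--Breiman theorem \cite[Appendix B]{Dow} gives $-j^{-1}\log\Prob(Z_j\mid\G)\to s$ almost surely. Together with (I1) and a union bound over $j$, this gives \eqref{c1}. Since the rotation has zero entropy, $s$ is the entropy of the process $(e_n,w_n)$ minus that of $(e_n)$. Thus $H(Z_k\mid E_k)=sk+o(k)$, so $I(Z_k;\G\mid E_k)=o(k)$, and (I1) gives \eqref{c2}. Finally, \eqref{c3} follows from (I3) and (I1).

For each value $E$ of $E_k$, define a measure $\rho_E$ as follows. For each word $Z$ satisfying \eqref{c1}, place the mass $\Prob(Z_k=Z\mid E_k=E)$ at the lower corner of the box $(E,Z)$. By \eqref{c1}, $\rho_E(\mathbf B(z,t))\le C\delta^{-\gamma/2}t^\alpha$ for $t\ge\delta$. We apply Lemma \ref{proj} to $\rho_E$ at scale $C_1\delta$, where $C_1$ is a large constant and $\kappa$ is the law of $v(0)$.

Let $\Omega'_k\subset\Omega_k$ be the event that the corner of $(E_k,Z_k)$ and the direction $v(0)$ do not form a heavy pair for $\rho_{E_k}$. By \eqref{c3},
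\[
\Prob(\Omega_k\setminus\Omega_k')\le\delta^{-\gamma/2}\sum_E\Prob(E_k=E)\,(\rho_E\times\kappa)(\text{heavy pairs})\le C\delta^{\gamma/2}.
\]
So $\Prob(\Omega_k')\to1$.

Now condition on $\G$. Since $\tau(0)=\pi_{v(0)}(x_0,y(0))$ modulo one, a value of $[\tau(0)]_k$ confines $(x_0,y(0))$ to boundedly many tubes of width $O(\delta)$ in the direction $(1,v(0))$. Suppose that such a tube meets a box belonging to $\Omega_k'$. If $C_1$ is large enough, the corners of all the boxes which meet the tube have total $\rho_{E_k}$-mass at most $C\delta^{\alpha-\eta}$. By \eqref{c2}, every possible value $u$ therefore satisfies
\[
\Prob(\Omega_k'\cap\{[\tau(0)]_k=u\}\mid\G)\le C\delta^{\alpha-2\eta}.
\]
It follows that $H([\tau(0)]_k\mid\G)\ge\Prob(\Omega'_k)(\alpha-2\eta)k\log B-O(1)$. Letting $k\to\infty$ and then optimising $\alpha$ and $\eta$ proves \eqref{gmin}.
\end{proof}

\section{Proof of the lower bound}\label{lower}

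A \emph{digit system} is a family of non-empty sets $A_{i,m}\subset\{0,\dots,p_i-1\}$, for $0\le i\le d$ and $m\geq1$, whose sizes $N_i=|A_{i,m}|$ do not depend on $m$. We associate with it
\[
K:=\prod_{i=0}^d\Big\{\sum_{m\ge1}u_mp_i^{-m}:u_m\in A_{i,m}\Big\}\subset\T^{d+1},\qquad\sigma:=\sum_{i=0}^d\frac{\log N_i}{\log p_i}.
\]
Given $v\in V$, define a pseudometric by
\[
\Delta_n(z,z'):=\sum_{i=0}^d\ \sum_{0\le m<a_i(n)}\|p_i^m(z_i-z_i')\|.
\]
We have $\Delta_n=O(n)$, and points at distance $O(p_0^{-n})$ are at $\Delta_n$-distance $O(1)$. Moreover $\Delta_{n+n'}$ is the sum of $\Delta_n$ and the $\Delta_{n'}$-distance between the magnified points.

The lower bound rests on the following uniform estimate.

\begin{prop}\label{lowcount}
For every $\epsilon>0$ there is $n_0$, depending only on $\epsilon$ and the bases, with the following property. For every $n\geq n_0$, every standard segment and every digit system with $\sigma>d$,
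\[
\big|\{0\le b<p_0^n:\Delta_n(z(bp_0^{-n}),K)\le\epsilon n\}\big|\geq p_0^{(\sigma-d-\epsilon)n}.
\]
\end{prop}

We begin with the equidistribution lemma. Fix $B$ and a finite set of labels. Suppose that each label $e$ specifies:
\begin{itemize}
\item a matrix $Q$, and hence the \emph{cells} $c\in\prod_i\{0,\dots,Q_{ii}-1\}$;
\item for each cell $c$, a probability vector $q_{e,c}$ on $\{0,\dots,B-1\}$ with positive entries;
\item a set $S_e$ containing a proportion at most $\beta<1$ of the cells.
\end{itemize}
A \emph{guided chain} starts from any $(v(0),\tau(0))$ and has any deterministic sequence of labels such that $e_n$ specifies $Q(n)$. At time $n$ it computes the cell $c(n):=\lfloor Q(n)\tau(n)\rfloor$, draws $b_n$ from $q_{e_n,c(n)}$ using fresh randomness, and moves according to \eqref{rec}.

\begin{lemma}\label{equi}
For any sequence of guided chains with lengths $m_l\to\infty$,
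\[
\limsup_{l\to\infty}\frac1{m_l}\sum_{n<m_l}\Prob(c(n)\in S_{e_n})\le\frac{(d+1)\log2}{\log(1/\beta)}.
\]
\end{lemma}

\begin{proof}
Take a limit process along a subsequence which realises the upper limit. Let $q_*>0$ be the least entry of the vectors $q_{e,c}$. By testing against non-negative continuous functions of the variables generating $\F_0$, we see that $\Prob(b_0=b\mid\F_0)\geq q_*$ for every $b$. So almost every ergodic component has $h>0$. Put $\Phi(k):=H([\tau(0)]_k\mid\G)$. Lemma \ref{key}, concavity of entropy and Fatou's lemma give
\begin{equation}\label{full}
\liminf_{k\to\infty}\Phi(k)/k\ge d\log B.
\end{equation}

If $\tau(0)$ lay on the boundary of a cell with probability $t$, we would have $\Phi(k)\le(d-t)k\log B+O(1)$. Hence $t=0$, and $c(0)$ is an almost surely continuous function of the process. The probability in the statement therefore passes to the limit, and so does the rule of the chain:
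\[
\Prob(b_0=b\mid\F_0)=q_{e_0,c(0)}(b).
\]
In particular, $b_0$ and $\tau(0)$ are independent given $c(0)$ and $\G$. Thus
\[
\Phi(k+1)=H(c(0)\mid\G)+H([\tau(0)]_{k+1}\mid c(0),b_0,\G).
\]
The fractional part of $Q(0)\tau(0)$ equals $\tau(1)-b_0v(1)$ modulo one. So, given $c(0)$, $b_0$ and $\G$, the value of $[\tau(1)]_k$ leaves at most $2^d$ possibilities for $[\tau(0)]_{k+1}$. By stationarity,
\[
\Phi(k+1)\le H(c(0)\mid\G)+\Phi(k)+d\log2.
\]
Iterating, and comparing with \eqref{full}, we find that $H(c(0)\mid\G)\ge d\log B-d\log 2$.

The number of cells is $\det Q(0)=B^d\prod_iv_i(1)/v_i(0)$, so $\Ex\log\det Q(0)=d\log B$. Therefore the conditional law of $c(0)$ given $\G$ has expected relative entropy at most $d\log2$ with respect to the uniform law on the cells. Now apply (I2) conditionally on $\G$.
\end{proof}

Next we show that most cells allow many suitable choices of the next block. Fix sizes $N_i$ with $\sigma>d$, and fix $\epsilon>0$. Let $E$ be a list of digit sets $A_{i,m}$, $m\le a_i(L)$. The list records the numbers $a_i(L)$, and so determines $Q$ and $\Delta_L$. We call $v$ \emph{compatible} with $E$ if $Q(v)=Q$. Let $K_E$ be the finite set of points whose digits lie in these sets and vanish afterwards. For a compatible $v$ and a cell $c$, put
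\[
F(c):=\Big\{0\le b<B:\Delta_L\Big(\big(\tfrac bB,\;Q^{-1}c+\tfrac bBv\big),K_E\Big)<\epsilon L\Big\}.
\]
Call $c$ \emph{rich} if $|F(c)|\geq B^{\sigma-d-\epsilon}$.

\begin{lemma}\label{step}
There is $\gamma>0$ such that the following holds for all large $L$, all $E$ and all $R$-invariant probability measures $\kappa$. For all compatible $v$ outside a set of $\kappa$-measure at most $B^{-\gamma}$, the proportion of cells which are not rich is at most $B^{-\gamma}$.
\end{lemma}

\begin{proof}
In this proof the constants do not depend on $L$. Let $\eta>0$ be small. The set $K_E$ has cardinality comparable to $B^\sigma$, and the uniform probability measure $\rho$ on it satisfies $\rho(\mathbf B(z,t))\le Ct^\sigma$ for $t\geq1/B$. Apply Lemma \ref{proj} with $\alpha=d-\eta$ and $\delta$ a large constant multiple of $1/B$, and let $\gamma_1$ be the resulting exponent. For $v$ outside a set of measure $CB^{-\gamma_1}$, at least half of the points of $K_E$ are not heavy. Fix such a compatible $v$.

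Assign each non-heavy point $(x,y)$ to the cell containing $y-xv$ modulo one. Each cell receives mass at most $CB^{-d+2\eta}$. The cells which receive less than $1/(4\det Q)$ account for at most a quarter of the mass. Hence there is a set $S$ of cells, of proportion at least $B^{-2\eta}/C$, each of which receives at least $B^{\sigma-d}/C$ points.

Points assigned to the same cell $c$ have different first coordinates $x=b/B$. Each is within $O(1/B)$ of $(b/B,Q^{-1}c+(b/B)v)$. So for $c\in S$ there are at least $B^{\sigma-d}/C$ values of $b$ for which the distance in the definition of $F(c)$ is $O(1)$.

Now write the $i$th coordinate of each cell in base $p_i$. This identifies the cells with strings of $n'\le CL$ digits. Changing one digit moves $Q^{-1}c$ in one coordinate by $jp_i^{-m}$ with $|j|<p_i$, which is a $\Delta_L$-distance of $O(1)$. So, for large $L$, every cell within Hamming distance $\epsilon L/C$ of $S$ is rich.

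For a product measure $P$ on strings of length $n'$, two sets at Hamming distance at least $t$ satisfy $P(S)P(S')\le\exp(-t^2/n')$; see \cite{Marton}. The proportion of cells which are not rich is therefore at most $CB^{2\eta}\exp(-\epsilon^2L/C)$. If $\eta$ is small enough in terms of $\epsilon$, this is at most $B^{-\eta}$ for large $L$. Take $\gamma=\min(\eta,\gamma_1/2)$.
\end{proof}

We call a compatible pair $(E,v)$ \emph{good} if the proportion of cells which are not rich is at most $B^{-\gamma}$. For fixed $E$ this is an open condition on $v$.

\begin{proof}[Proof of Proposition \ref{lowcount}]
Take any sequence of segments and digit systems, with lengths $n_l\to\infty$. Passing to a subsequence, we may assume that the sizes $N_i$ are constant. It suffices to show that, for each small $\epsilon$, the estimate holds with $C\epsilon$ in place of $\epsilon$ along a further subsequence, where $C$ depends only on the bases.

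We first choose $L$. Magnify one digit at a time, and label time $n$ by the list of the sets $A_{i,m}$ with $a_i(n)<m\le a_i(n+1)$. Along a subsequence, the empirical distributions of the shifts of the sequence of labels and directions converge to a stationary law. Under this law, the word $E_L$ of $L$ consecutive labels has mutual information $o(L)$ with the initial direction, by (I3). Apply (I2) to their joint law and the product of their marginals. By Lemma \ref{step}, the probability that the pair is not good is at most $o(L)/(\gamma L\log p_0)$.

Fix $L$ so large that this probability is less than $\epsilon$ and that $(d+1)\log 2<\epsilon\gamma\log B$. As goodness is an open condition, for large $l$ fewer than $\epsilon n_l$ of the times $n<n_l$ fail to begin a good pair. So along some residue class modulo $L$ the proportion of such times is less than $2\epsilon$. Divide the digits of $x$ into $m_l\geq n_l/L-2$ steps of length $L$ along this class. Set the leftover digits at the two ends equal to zero.

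We choose the other digits by a guided chain. The new label of a step records $Q$, the function $c\mapsto F(c)$, and whether the step is good. There are finitely many such labels. If the step is good and $c$ is rich, let
\[
q_{e,c}=(1-\epsilon)\,\mathrm{Unif}(F(c))+\epsilon\,\mathrm{Unif}\{0,\dots,B-1\}.
\]
Otherwise let $q_{e,c}$ be uniform. For a good step let $S_e$ be the set of cells which are not rich, and for any other step let $S_e$ be empty.

Say that step $n$ \emph{succeeds} if it is good, $c(n)$ is rich, and $b_n\in F(c(n))$. By Lemma \ref{equi} with $\beta=B^{-\gamma}$, the expected proportion of steps which fail is at most $4\epsilon$ for large $l$. So with probability at least $1/2$ the proportion is at most $8\epsilon$. At a successful step, the value chosen has conditional probability at most $1/|F(c)|\le B^{-(\sigma-d-\epsilon)}$. There are therefore at least
\[
\tfrac12B^{(\sigma-d-\epsilon)(1-8\epsilon)m_l}
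\]
digit strings $b$ with at most $8\epsilon m_l$ failures.

Fix one of these strings. At each successful step, the magnified image of $z(bp_0^{-n_l})$ is within $O(1/B)$ of the point appearing in the definition of $F(c(n))$. It is therefore within $\Delta_L$-distance $\epsilon L+O(1)$ of a point of $K_E$. Concatenate the digits of these points, using arbitrary permitted digits elsewhere. This gives $z^*\in K$ with
\[
\Delta_{n_l}(z(bp_0^{-n_l}),z^*)\le m_l(\epsilon L+O(1))+O(\epsilon m_lL)+O(L).
\]
We may also require that $L>1/\epsilon$. The right side is then $O(\epsilon n_l)$, as needed.
\end{proof}

To pass to invariant measures, let $\D:=\prod_i\{0,\dots,p_i-1\}$. We view a word in $\D^k$ as an array with rows $0,\dots,d$, and associate with it the box of points whose expansions begin with those rows. Put $s_i:=(h_i-h_{i-1})/\log p_i$. We measure distances between measures in the Wasserstein metric.

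\begin{lemma}\label{types}
Given $\epsilon>0$ and $k'\ge1$, there are a multiple $k$ of $k'$ and a non-empty set $\W\subset\D^k$ with the following properties.
\begin{enumerate}
\item[(i)] If $z$ lies in the closed box of a word of $\W$, then $\frac1k\sum_{m<k}\delta_{T^mz}$ is within $\epsilon$ of $\mu$.
\item[(ii)] Any choice of rows $0,\dots,i-1$ which occurs in $\W$ occurs with at least $p_i^{k(s_i-\epsilon)}$ different rows $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $r$ large, and a rational probability vector $P$ on $\D^r$ very close to the distribution of the first $r$ digits under $\mu$. Let $M$ be a large multiple of $k'$ and of the denominators of $P$, and put $k=rM$. Let $\W$ consist of the concatenations of $M$ words of length $r$ with frequencies exactly $P$. A Birkhoff sum of length $r$ of a $1$-Lipschitz function varies by $O(1)$ on the box of a word of length $r$. This gives (i).

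Let $P_i$ be the marginal of $P$ on rows $0,\dots,i$. By symmetry under permutations of the $M$ words, the number in (ii) is a ratio of multinomial coefficients. It equals $\exp(M(H(P_i)-H(P_{i-1}))+O(\log M))$. Since $H(P_i)/r$ is as close as we wish to $h_i$, (ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
The reflections $z_i\mapsto-z_i$ commute with $T$ and preserve $D$. So we may assume that $\ell$ is parametrised by $z(x)=(x,\lambda_1x+t_1,\dots,\lambda_dx+t_d)$, with every $\lambda_i>0$.

If $n$ is a multiple of $k$, put $a_0^k(n)=n$. For $i\geq1$ let $a_i^k(n)$ be the multiple $a$ of $k$ such that $\lambda_ip_i^{a}p_0^{-n}\in[1,p_i^k)$. For large $n$, multiplication of the coordinates by $p_i^{a_i^k(n)}$ sends the part of $\ell$ above a $p_0$-adic interval of level $n$ onto a standard segment for the bases $p_i^k$. Note that
\begin{equation}\label{lag}
a_i^k(n)=n\frac{\log p_0}{\log p_i}+O(k).
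\end{equation}
Thus row $i-1$ runs ahead of row $i$ by an amount proportional to $n$.

Take $\epsilon_j\downarrow0$ with $(d+1)\epsilon_0<D(\mu)-d$. Let $k_j$ and $\W_j$ be given by Lemma \ref{types} for $\epsilon_j$, with $k_j$ dividing $k_{j+1}$. Put $\epsilon_j'=\epsilon_jp_d^{-k_j}$. Choose $n_j$, large in terms of $k_j$ and $\epsilon_j$, so that Proposition \ref{lowcount} applies to the bases $p_i^{k_j}$ with parameter $\epsilon'_j$. Put $r_j=k_jn_j$.

Next choose $0=M_0<M_1<\cdots$, with $M_j$ a multiple of $r_{j-1}r_j$. By \eqref{lag} we can make these grow so quickly that $r_j/M_j\to0$ and, for $n\geq M_j$ and $i\ge1$,
\begin{equation}\label{ahead}
M_{j-1}+k_j<a_i^{k_j}(n),\qquad a_i^{k_j}(n+r_j)\le a_{i-1}^{k_j}(n)-k_j.
\end{equation}
Call an infinite array of digits \emph{admissible} if, for every $j$, its columns in $(M_j,M_{j+1}]$ form a concatenation of words of $\W_j$. By Lemma \ref{types}(i), an admissible array represents a point of $\Gen(\mu)$.

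We construct nested $p_0$-adic intervals, each carrying a partially filled admissible array. Begin with an interval of level $M_1$ contained in the parameter interval of $\ell$. At a level $n\in[M_j,M_{j+1})$ which is a multiple of $r_j$, row $i$ will have been filled up to position $a_i^{k_j}(n)$. To arrange this when $n=M_j$, we fill any missing positions in an arbitrary admissible way. For $j\geq2$ there are fewer than $k_j$ of them in each row.

Consider the step from $n$ to $n+r_j$. By \eqref{ahead}, the rows with index less than $i$ are already known at all the positions now to be filled in row $i$. So the admissible ways to fill row $i$ form a product, over blocks of length $k_j$, of sets which are already determined. By Lemma \ref{types}(ii), each of these sets has at least $p_i^{k_j(s_i-\epsilon_{j-1})}$ elements. Passing to subsets and extending arbitrarily, we obtain a digit system for the bases $p_i^{k_j}$ with $\sigma\ge D(\mu)-(d+1)\epsilon_{j-1}$.

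Proposition \ref{lowcount} now provides at least
\begin{equation}\label{children}
p_0^{(D(\mu)-d-(d+2)\epsilon_{j-1})r_j}
\end{equation}
subintervals of level $n+r_j$, each with a continuation of the array. Let $x$ lie in one of them, and let $z^*$ be represented by any completion of its array. In the bases $p_i^{k_j}$, the magnified images of $z(x)$ and $z^*$ are at $\Delta_{n_j}$-distance at most $\epsilon_j'n_j+O_{k_j}(1)\le2\epsilon_j'n_j$. Since $\sum_{m<k}\|p^mu\|\le p^k\|u\|$, it follows that
\begin{equation}\label{shadow}
\sum_{i=0}^d\ \sum_{a_i^{k_j}(n)\le m<a_i^{k_j}(n+r_j)}\|p_i^m(z_i(x)-z_i^*)\|\le2\epsilon_jr_j.
\end{equation}

Let $X$ be the limit set of the construction. Each $x\in X$ comes with an admissible array, which represents some $z^*\in\Gen(\mu)$. Summing \eqref{shadow}, and using $k_j\le r_j=o(M_j)$, we find that
\[
\frac1n\sum_{m<n}\operatorname{dist}(T^mz(x),T^mz^*)\to0.
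\]
Hence $z(x)\in\Gen(\mu)$. Finally, divide mass equally among the subintervals at each step. By \eqref{children} and $r_j=o(M_j)$, each $p_0$-adic interval of level $n$ receives mass at most $p_0^{-(D(\mu)-d-o(1))n}$. The mass distribution principle gives $\dimH X\geq D(\mu)-d$.
\end{proof}

\section{Proof of the upper bound}\label{upper}

Lemma \ref{key} also yields a counterpart of Proposition \ref{lowcount}. For $d=1$ and digit sets which do not depend on $m$, it follows from the theorem of Shmerkin \cite{Shm} and Wu \cite{Wu}. We write $t^+=\max(t,0)$.

\begin{prop}\label{upcount}
For every $\epsilon>0$ there is $n_0$, depending only on $\epsilon$ and the bases, with the following property. For every $n\geq n_0$, every standard segment and every digit system, at most $p_0^{((\sigma-d)^++\epsilon)n}$ of the $p_0$-adic intervals of level $n$ contain a point $x$ with $z(x)\in K$.
\end{prop}

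\begin{proof}
Otherwise there are counterexamples with $n_l\to\infty$ and constant sizes $N_i$. In each of them, choose one such $x$ in every interval counted, and pick one of these points uniformly at random. Take $L=1$, and let $b_0,b_1,\dots$ be the digits of the chosen point, using the expansion which begins with the digits of its interval. Label time $n$ by the sets $A_{i,m}$ with $a_i(n)<m\le a_i(n+1)$. Then
\[
\sum_{n<n_l}H(b_n\mid b_0,\dots,b_{n-1})\geq((\sigma-d)^++\epsilon)\,n_l\log p_0.
\]

Pass to a limit process. The $\sigma$-algebra $\F_0$ is generated by an increasing sequence of finite partitions with null boundaries, each depending on finitely many of the generating variables. Before the limit is taken, these variables are functions of the time $n$ and of $b_0,\dots,b_{n-1}$. Conditioning on each partition in turn, we obtain
\[
h\geq((\sigma-d)^++\epsilon)\log p_0.
\]
Some ergodic component satisfies the same inequality, together with the following almost sure property, which is preserved under the weak limit. For every $k$, the point $(x_0,y(0))$ is within $O(p_0^{-k})$ of the set $K_{E_k}$ specified by the labels.

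This set has $O(p_0^{\sigma k})$ points, so $s\le\sigma\log p_0$. Lemma \ref{key} then gives $h\le(\sigma-d)\log p_0$, a contradiction.
\end{proof}

\begin{lemma}\label{cover}
Let $\W\subset\D^k$ and $s_i'\in[0,1]$. Suppose that any choice of rows $0,\dots,i-1$ occurs in $\W$ with at most $p_i^{ks_i'}$ different rows $i$. Let $U$ be the union of the half-open boxes of the words of $\W$. Let $Y$ be the set of points whose orbits visit $U$ with lower frequency greater than $1-\epsilon$. Then every oblique segment $\ell$ satisfies
\[
\dimP(Y\cap\ell)\le\Big(\sum_is_i'-d\Big)^++\frac{\epsilon\log|\D|+k^{-1}\log2}{\log p_0}.
\]
\end{lemma}

\begin{proof}
Proposition \ref{upcount} is unaffected by the signs of the slopes, since a reflection takes a digit system to a digit system. We use the notation $a_i^k(n)$ from Section \ref{lower}, with $|\lambda_i|$ in place of $\lambda_i$. A \emph{box of level $n$} prescribes row $i$ up to position $a_i^k(n)$, for each $i$.

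It suffices to bound the upper box dimension of the set of $z\in\ell$ such that, for every $N\geq N_0$, fewer than $\epsilon N$ of the first $N$ iterates lie outside $U$. Fix a large $N$. For each such $z$, some residue class modulo $k$ contains fewer than $\epsilon N/k$ of these exceptional times. Applying one of $T^0,\dots,T^{k-1}$ changes the covering numbers by a bounded factor, so we may take this class to be $0$. Fix the positions of the exceptional blocks of length $k$, and all the digits in them. There are $O(2^{N/k}|\D|^{\epsilon N})$ ways to do so.

Let $\eta>0$, let $n_0$ be large, and put $r=kn_0$. By \eqref{lag}, $a_i^k(n+r)\le a_{i-1}^k(n)$ once $n$ exceeds a constant. A box of level $n$, together with the data just fixed, then confines each new block of row $i$ to a known set of size at most $p_i^{ks_i'}$. Enlarge these sets to form a digit system for the bases $p_i^k$, with $\sigma\le\sum_is_i'$. By Proposition \ref{upcount}, the box contains at most
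\[
C_k\,p_0^{((\sum_is'_i-d)^++\eta)r}
\]
boxes of level $n+r$ which meet our set. Here $C_k$ does not depend on $n_0$. Multiply these bounds up to level $N$. Letting $N\to\infty$, then $n_0\to\infty$, and then $\eta\to0$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii) and Corollary \ref{bases}]
Let $\mu$ be ergodic, let $\epsilon>0$, and let $k$ be large. Apply the Shannon--McMillan theorem to each projection of $\mu$. This gives a set $\W_0\subset\D^k$ of measure greater than $1-\epsilon$ such that, for every $i$, the rows $0,\dots,i$ of each of its words have measure between $e^{-k(h_i+\epsilon)}$ and $e^{-k(h_i-\epsilon)}$. Any choice of the earlier rows therefore occurs in $\W_0$ with at most $e^{k(h_i-h_{i-1}+2\epsilon)}$ rows $i$.

Let $\W$ consist of the words whose boxes equal or touch a box of $\W_0$. This multiplies the last bound by at most $3^{d+1}$. The corresponding set $U$ contains an open set of measure greater than $1-\epsilon$, so $\Gen(\mu)\subset Y$. Apply Lemma \ref{cover}, and let $k\to\infty$ and $\epsilon\to0$. We obtain $\dimP(\Gen(\mu)\cap\ell)\le(D(\mu)-d)^+$. Together with part (i), this proves part (ii).

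The lower bound in Corollary \ref{bases} is Theorem \ref{main}(i) for the diagonal and $\mu=\mu_0\times\dots\times\mu_d$. For the upper bound, construct a set of words as above for each $\mu_i$ separately, and let $\W$ be their product. If every coordinate of a point is generic, its orbit visits $U$ with lower frequency greater than $1-(d+1)\epsilon$. So Lemma \ref{cover} applies again.
\end{proof}

\section{Integers with restricted digits}\label{int}

\begin{proof}[Proof of Theorem \ref{integers}]
Let $k$ be large and put $P_i=p_i^k$. As the digit set in base $P_i$, take the blocks which begin with the digits $0,1$ and have their other $k-2$ digits in $A_i$. The resulting digit system has exponent $(1-2/k)\sigma$.

Choose $n$ with $P_0^n\le N<P_0^{n+1}$, and choose $a_i$ so that $v_i:=P_0^nP_i^{-a_i}\in[1,P_i)$. On the standard segment with this $v$ and with $\tau=0$, we have $a_i(n)=a_i$ and
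\[
z_i(bP_0^{-n})=bP_i^{-a_i}\pmod 1.
\]
So the first $a_i$ digits of this coordinate are the base-$P_i$ digits of $b$, apart from at most one leading digit. For any $\eta>0$ and large $n$, Proposition \ref{lowcount} gives at least $P_0^{((1-2/k)\sigma-d-\eta)n}$ integers $b<P_0^n$ for which this point $z$ is within $\Delta_n$-distance $\eta n$ of some $z^*\in K$.

Every block of $z_i^*$ begins with $0,1$. Hence $P_i^mz_i^*$ is at distance at least $p_i^{-k-2}$ from the multiples of $1/P_i$. It follows that the $(m+1)$st blocks of $z_i$ and $z_i^*$ agree whenever $\|P_i^m(z_i-z_i^*)\|<p_i^{-k-2}$. So at most $p_i^{k+2}\eta n$ blocks disagree. The number of base-$p_i$ digits of $b$ outside $A_i$ is thus $O((k^{-1}+p_d^{k+2}\eta)\log N+k)$. Taking $k$ large and then $\eta$ small proves the lower bound.

For the upper bound, consider the integers $b\in[p_0^{n-1},p_0^n)$, and use the same segment with $k=1$. The positions and values of the exceptional digits can be chosen in $N^{O(\epsilon\log(1/\epsilon))+o(1)}$ ways; we count the boundedly many leading zeros as exceptional. For each choice, the remaining possibilities lie in a digit system of sizes $|A_i|$. Apply Proposition \ref{upcount} and sum over $n$.

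Finally, suppose that the $p_i$ are odd primes. By Kummer's theorem, the exponent of $p_i$ in $\binom{2b}{b}$ is the number of carries in the base-$p_i$ addition $b+b$. Each digit greater than $(p_i-1)/2$ forces a carry, so the upper bound follows from the one just proved. In the construction for the lower bound, an agreeing block has all its digits at most $(p_i-1)/2$, and its leading $0$ prevents a carry from leaving it. So carries occur only in the disagreeing blocks and the blocks immediately above them, apart from $O(k)$ leading positions. Their number is $O(p_d^{k+2}\eta\log N+k)$, and the lower bound follows.
\end{proof}

\section{Remarks}

The exceptional digits in Theorem \ref{integers} are essential to our method. They make all the transition probabilities in Lemma \ref{equi} positive, and they allow the use of concentration in Lemma \ref{step}. Birkhoff averages do not detect a set of digits of density zero, which is why Theorem \ref{main} is exact while our version of Graham's problem is approximate. The constant $n_0$ in Proposition \ref{lowcount} comes from compactness, and we obtain no rate.

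Some assumption on the bases is needed. For example, a number which is normal in base $2$ is normal in base $4$, so Corollary \ref{bases} fails for this pair.

Corollary \ref{birk} determines the least dimension of $\Lambda^\varphi_\alpha\cap\ell$ as $\ell$ varies, but not the greatest. A point of $\Lambda^\varphi_\alpha$ may spend long stretches following measures with $D(\mu)<d$, and Lemma \ref{cover} does not record any loss of dimension from these stretches. Does equality hold in Corollary \ref{birk} for every oblique segment?

\end{document}
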